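\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfh}{\mathsf{h}}
\newcommand{\ih}{\mathsf{ih}}
\newcommand{\IM}{\mathsf{IM}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CP}{\mathcal{P}}
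\newcommand{\HO}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Bet}{\mathrm{Bet}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cms}{/\!\!/}

\title{Intersection motives and cohomological integrality for quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the intersection complex of any GIT quotient of a smooth complex variety is the realization of a Chow motive, as conjectured by Corti and Hanamura. We also prove their motivic decomposition conjecture for all morphisms given by variation of GIT. Both results come from an explicit decomposition theorem for the map from a smooth quotient stack to its good moduli space. It extends the cohomological integrality theorem from symmetric quotient stacks to arbitrary ones, and from mixed Hodge modules to motives. The projectors are built from parabolic induction and restriction by means of a Mackey formula.
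\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Intersection cohomology and algebraic cycles}
Let $g\colon Z\to X$ be a resolution of a complex variety. By the decomposition theorem, $\IH^*(X)$ is a direct summand of $\HO^*(Z)$. Corti and Hanamura \cite{CH} conjectured that the decomposition theorem lifts to Chow motives over $X$. In particular, $X$ should have an \emph{intersection motive}: a cycle on $Z\times_XZ$, idempotent modulo rational equivalence, which cuts out the intersection complex. They derived this from the standard conjectures and Murre's conjectures. In general, the cohomological projectors are known to be motivated \cite{dCM2}, but not to be algebraic. The known cases of the conjecture include semismall maps \cite{dCM1} and various compactifications of modular varieties \cite{GHM,Wil}. They rely on a resolution whose fibers are well understood.

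Many singular moduli spaces are GIT quotients of smooth varieties. This is the case for moduli of hypersurfaces, of quiver representations, and of vector bundles or principal bundles on a curve. We construct the intersection motive of every such quotient. The quotient stack takes the place of the resolution.

\subsection{Cohomological integrality}
Let $\FX=Y/G$ be the quotient stack of a smooth variety by a reductive group, with good moduli space $\pi\colon\FX\to X$. Kinjo \cite{Kin} proved that $\pi_*\Q$ is a direct sum of shifted simple perverse sheaves. Integrality theorems identify the summands.

\subsubsection{Symmetric quivers}
For symmetric quivers, integrality was conjectured by Kontsevich and Soibelman \cite{KS} and proved by Efimov \cite{Efi}. Meinhardt and Reineke \cite{MR} identified the generators with intersection cohomology.

\subsubsection{Symmetric stacks}
These results were extended to arbitrary reductive groups and to stacks by Hennecart \cite{Hen1,Hen2}, by Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u{a}durariu \cite{BDIKP}, and by Hennecart and Kinjo \cite{HK}. All these works assume a form of self-duality of the tangent spaces at closed points. This assumption already fails for plane cubics. For general GIT quotients, the intersection Betti numbers are obtained by Kirwan's algorithm \cite{Kir}, which goes through a sequence of blow-ups.

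\subsubsection{The Mackey formula}
The cohomological Mackey formula of Hennecart \cite{HenM} computes the restriction of an induced class on the quotient stack of a representation. Its proof localizes the flag variety at a central torus of the target Levi subgroup, and each fixed component contributes a ratio of Euler classes. This method has two features that we use: it needs no symmetry, and the operations it compares are algebraic correspondences.

\subsection{Main results}
Let $G$ be a connected reductive group with maximal torus $T$, Weyl group $\sfW$ and Lie algebra $\Fg$. Let $Y$ be a smooth connected $G$-variety with a quasi-projective good quotient $X=Y\cms G$. We write $\CI_X$ for the intersection complex, normalized to be $\Q$ in degree $0$ on the smooth locus.

\subsubsection{Stable faces}
A \emph{face} is a pair $\alpha=(S,Y_\alpha)$ of a subtorus $S\subseteq T$ and a connected component of $Y^S$. Put $L_\alpha=Z_G(S)$ and $X_\alpha=Y_\alpha\cms L_\alpha$. The natural map $\iota_\alpha\colon X_\alpha\to X$ is finite. The face is \emph{stable} if $L_\alpha/S$ has a closed orbit in $Y_\alpha$ with finite stabilizer. The stable faces form a finite $\sfW$-set $\FF$. We let $\sfW_\alpha$ be the stabilizer of $Y_\alpha$ in $N_G(S)/L_\alpha$.

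For a nonzero character $\chi$ of $S$, let $m_\chi$ be its multiplicity in $\mathrm{T}_yY$, $y\in Y_\alpha$, minus its multiplicity in $\Fg$. The nonzero weights of $\mathrm{T}_yY\oplus\Fg$ cut the real cocharacter space of $S$ into chambers $C$. Writing $\Q[\Fs]=\HO^*(BS)$, we define
\begin{equation}\label{eq:J}
 k_C\coloneqq\prod_{\chi(C)<0}\chi^{m_\chi},\qquad
 J_\alpha\coloneqq\sum_Ck_C\,\Q[\Fs]\subseteq\mathrm{Frac}\,\Q[\Fs].
\end{equation}
This is a graded $\sfW_\alpha$-stable fractional ideal, which we call the \emph{chamber ideal}.

\subsubsection{Integrality without symmetry}
\begin{theorem}[=Theorem~\ref{thm:integrality}]\label{thm:A}
There is an isomorphism of complexes of mixed Hodge modules
\[
 \pi_*\Q_{\FX}\cong\bigoplus_{\alpha\in\FF/\sfW}\bigl(\iota_{\alpha*}\CI_{X_\alpha}\otimes J_\alpha\bigr)^{\sfW_\alpha}.
\]
\end{theorem}
For symmetric stacks, $J_\alpha$ is principal and this is the known integrality theorem. Applying vanishing cycles gives a decomposition of the critical cohomology of any invariant function on $Y$ (Corollary~\ref{cor:critical}).

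\subsubsection{Intersection motives}
We write $\one$ for the unit motive. The following is our main theorem.

\begin{theorem}[=Theorem~\ref{thm:motivic}+Proposition~\ref{prop:IM}]\label{thm:B}
Up to isomorphism, there is a unique indecomposable Chow motive $\IM_X$ over $X$ which restricts to $\one$ on a dense open subset. Its Betti realization is $\CI_X$, and it is a direct summand of $g_*\one_Z$ for every projective resolution $g\colon Z\to X$. Moreover,
\[
 \pi_*\one_{\FX}\cong\bigoplus_{\alpha\in\FF/\sfW}\bigl(\iota_{\alpha*}\IM_{X_\alpha}\otimes J_\alpha\bigr)^{\sfW_\alpha}.
\]
\end{theorem}

\begin{theorem}[Motivic decomposition = Theorem~\ref{thm:vgit}]\label{thm:C}
Let $Y'\subseteq Y$ be a nonempty invariant open subset with a quasi-projective good quotient $X'$, such that $f\colon X'\to X$ is proper. Then $f_*\IM_{X'}$ is a finite direct sum of Chow motives, each of which realizes to a shifted simple perverse sheaf.
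\end{theorem}
If $X'$ is smooth, then $\IM_{X'}=\one$ and this is the conjecture of Corti and Hanamura for $f$.

When $X$ is projective, the pushforward of $\IM_X$ to a point is a classical Chow motive $\ih(X)$ with cohomology $\IH^*(X)$. We show that the intersection motive of a GIT quotient of a smooth projective variety $\overline Y$ is a summand of a sum of Tate twists of the motive of $\overline Y$. For semistable bundles of any rank and degree on a curve, it lies in the tensor category generated by the curve (Corollary~\ref{cor:absolute}).

\subsection{Connection to other works}
Proposition~\ref{prop:mackey} is proved by the method of \cite{HenM}. Our observation is that only the double cosets normalizing the face contribute over its stable locus. The formula then shows that restriction splits a specific part of the induction map. A Mackey filtration for sheaves on smooth stacks is constructed in \cite{BH}. Our faces are those of the component lattice \cite{BHIK}, written for a quotient stack. Woolf \cite{Woo} showed that intersection cohomology is a summand of equivariant cohomology.

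Detecting summands through the map from costalks to stalks goes back to de Cataldo and Migliorini \cite{dCM3}. The use of weight structures and nilpotent ideals to control extensions of Chow motives is due to Wildeshaus \cite{Wil}. Lemma~\ref{lem:tate} and Proposition~\ref{prop:IM} are elementary instances of his approach.

\subsection{Further directions}
We do not address the conjecture of Corti and Hanamura for arbitrary varieties. We expect our results to hold for all smooth stacks with good moduli spaces, but we prove them only for quotient stacks. It would also be interesting to lift the BPS sheaves of $0$-shifted symplectic stacks \cite{BDIKP} to Chow motives.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects what we need about weights and motives. Faces are studied in \S\ref{sec:faces} and the Mackey formula is proved in \S\ref{sec:mackey}. We prove Theorem~\ref{thm:A} in \S\ref{sec:integrality}, and Theorems~\ref{thm:B} and~\ref{thm:C} in \S\ref{sec:motives}. Section~\ref{sec:examples} gives examples.

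\subsection{Conventions and Notations}
\begin{enumerate}
\item Varieties are quasi-projective over $\C$. Sheaves, Chow groups and motives have rational coefficients, and functors are derived.
\item We set $\LL=\one(-1)[-2]$. Let $J=\bigoplus_jJ^j$ be graded by polynomial degree, with $J^j$ finite-dimensional and zero for $j\ll0$. We write $M\otimes J=\bigoplus_jM\otimes J^j\otimes\LL^j$, both for motives and for complexes.
\item We write $\sfh(\FX)$ for the pushforward of $\one_\FX$ to a point. We put $K=\pi_*\Q_\FX$ and $\sfK=\pi_*\one_\FX$.
\item Mixed Hodge modules on quotient stacks are computed, in each bounded range of degrees, on finite-dimensional approximations.
\end{enumerate}

\section{Weights and motives on quotient stacks}\label{sec:prelim}

\subsection{Lowest weights}
\begin{lemma}\label{lem:weights}
Let $Z'\to Z$ be a proper surjective morphism of $G$-varieties. The image of $\HO^{\BM}_k(Z'/G)\to\HO^{\BM}_k(Z/G)$ contains the lowest weight part $W_{-k}\HO^{\BM}_k(Z/G)$.
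\end{lemma}
\begin{proof}
Passing to an approximation, we may assume $G=1$. The proper descent spectral sequence filters the kernel of $\HO^k_c(Z)\to\HO^k_c(Z')$ by subquotients of groups $\HO^b_c(Z'\times_Z\dots\times_ZZ')$ with $b<k$. So this kernel has weights $<k$, which is the dual statement.
\end{proof}

\subsection{Relative motives}
Let $\DM(X)$ be the category of rational motives over $X$ \cite{CD}. It extends to quotient stacks by descent \cite{RS,Kha}. We use the following standard facts.
\begin{enumerate}[(M1)]
\item The six operations satisfy smooth and proper base change, localization and homotopy invariance. There are Chern classes, and Gysin maps for proper representable morphisms of smooth stacks. Pullback along a surjective morphism of varieties is conservative. Constructible motives on varieties are compact.
\item The Betti realization $\Bet$ commutes with direct sums and pullbacks, and with all six operations on constructible motives over varieties \cite{Ayo}. It respects Chern classes and Gysin maps. There is an exchange morphism $\Bet(\sfK)\to K$.
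\item Constructible motives over $X$ carry a bounded weight structure \cite{Heb,Bon}. Its heart consists of the \emph{Chow motives}: the summands of finite sums of motives $g_*\one_Z\otimes\LL^n$, with $Z$ smooth and $g$ projective. This is the category of Corti and Hanamura \cite{Jin}. Having weights $\leq0$ can be checked on the strata of a stratification. A morphism between the restrictions of two Chow motives to an open subset extends to $X$.
\item Let $Y$ be a smooth $G$-variety and $\pi\colon Y/G\to X$ any morphism to a variety. Then $\Hom(g_*\one_Z\otimes\LL^n,\pi_*\one[m])$ is an equivariant higher Chow group $\CH^G_*(Z\times_XY,-m)$ \cite{EG,KR}. Hence, for a Chow motive $N$ over $X$, we have $\Hom(N,\pi_*\one[m])=0$ for $m>0$. For $m=0$, restriction to an invariant open subset of $Y$ is surjective on this group.
\end{enumerate}

\subsection{Stratified Tate motives}
\begin{definition}
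A motive $M\in\DM(X)$ is \emph{stratified Tate} if there is a finite, jointly surjective family of morphisms $h\colon U\to X$, with $U$ smooth and connected, such that each $h^*M$ is of the form $\one_U\otimes J$.
\end{definition}

\begin{lemma}\label{lem:tate}
\begin{enumerate}
\item Stratified Tate motives are preserved by finite sums, direct summands, the functors $-\otimes J$ and finite pushforwards.
\item A morphism of stratified Tate motives is invertible if its realization is invertible.
\item Let $M$ be stratified Tate with bounded realization. Then $M$ is constructible of weights $\leq0$, and the kernel of $\End(M)\to\End(\Bet M)$ is nilpotent. If $\Bet M\cong\Q$ on a dense open subset, then $M\cong\one$ on a dense open subset.
\end{enumerate}
\end{lemma}
\begin{proof}
Two families as in the definition have a common refinement. Over $U$, we have $\Hom(\LL^j,\LL^k)=\CH^{j-k}(U)$, which is zero for $j<k$ and $\Q$ for $j=k$. A morphism $\one_U\otimes J\to\one_U\otimes J'$ is therefore a block triangular matrix. Its diagonal blocks are the maps induced on the cohomology sheaves of the realizations. If they are invertible, the morphism is invertible on each finite partial sum $\bigoplus_{j\leq n}$, and so it is invertible. With (M1), this gives (2).

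An idempotent $e$ is conjugate to its diagonal part $e_0$ by the invertible matrix $ee_0+(1-e)(1-e_0)$. This gives stability under summands. Let $\iota\colon X'\to X$ be finite and $M$ stratified Tate on $X'$. Every irreducible closed subset of $X$ is dominated by a smooth connected $U$ such that $(U\times_XX')_{\mathrm{red}}$ is a disjoint union of copies of $U$, each factoring through a member of the family for $M$. Indeed, this holds over the algebraic closure of the function field. Proper base change and Noetherian induction show that $\iota_*M$ is stratified Tate. The rest of (1) is clear.

For (3), taking generic multisections gives a finite stratification of $X$ by smooth connected strata, each with a finite \'etale Galois cover $h$ such that $h^*M\cong\one\otimes J$. Here $J$ is finite-dimensional. On the stratum, $M$ is a summand of the Chow motive $h_*h^*M$. So $M$ is constructible of weights $\leq0$.

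Endomorphisms with zero realization are strictly triangular on these covers, and $h^*$ is faithful. Hence a power of the kernel vanishes on every stratum. If $u$ vanishes on an open subset and $v$ on its closed complement $i$, then $u$ factors through $i_*i^*M$, and so $uv=0$. Nilpotence follows by induction on the number of strata.

Finally, if $\Bet M\cong\Q$ on an open stratum, the Galois group acts trivially on $\Hom(\one,h^*M)=\Q$. A generator descends to a morphism $\one\to M$ on that stratum, which is invertible by (2).
\end{proof}

\subsection{Stalks of the direct image}
The first two assertions below are known \cite{Kin}.

\begin{proposition}\label{prop:stalks}
\begin{enumerate}
\item If $y\in Y$ has closed orbit and image $x\in X$, then restriction to this orbit gives $\HO^*(K_x)\cong\HO^*(BG_y)$.
\item The complex $K$ is pure of weight $0$. It is therefore a direct sum of shifted simple Hodge modules.
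\item The motive $\sfK$ is stratified Tate, and $\Bet(\sfK)\to K$ is an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $H=G_y$, and write the normal space to the orbit as $N=N^H\oplus N'$. By Luna's slice theorem \cite{Lun1}, an \'etale neighbourhood of $x$ has an \'etale map to $N^H\times N'\cms H$, and the pullbacks of $\FX$ and $N/H$ to it are isomorphic. Let $o$ be the vertex of the cone $X_0=N'\cms H$, and let $U$ be the preimage of $N^H\times\{o\}$. Then $U$ is smooth, and its image is a neighbourhood of $x$ in its Luna stratum. Finitely many such $U$ cover $X$. By smooth base change, it suffices to study the fiber at $o$ of the direct image from $N'/H$.

Let $a\colon X_0\to\mathrm{pt}$. For any $\mathbf G_m$-equivariant motive or complex $M$ on $X_0$, the map $a_*M\to o^*M$ is invertible. We recall Springer's argument \cite{Spr}. By localization, we may assume $o^*M=0$. Let $m,\mathrm{pr}\colon\mathbf A^1\times X_0\to X_0$ be the action and the projection. Then $m^*M$ is extended by zero from $\mathbf G_m\times X_0$, so equivariance gives a map $m^*M\to\mathrm{pr}^*M$. Consider the composite
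\[
 a_*M\to(a\,\mathrm{pr})_*m^*M\to(a\,\mathrm{pr})_*\mathrm{pr}^*M\cong a_*M.
\]
Restriction to $1\in\mathbf A^1$ shows that it is invertible, and restriction to $0$ shows that it is zero. So $a_*M=0$.

The fibers at $o$ are thus $\sfh(N'/H)=\sfh(BH)$ and $\HO^*(BH)$. This proves (1). The stalks of $K$ are pure, so $K$ has weights $\leq0$. It has weights $\geq0$ as a direct image from a smooth stack, which gives (2).

Let $S$ be a maximal torus of $H$. The map $BS\to BH$ is a composite of an affine bundle, a flag bundle and a finite \'etale cover. Gysin maps then exhibit $\sfh(BH)$ as a summand of $\sfh(BS)=\one\otimes\Q[\Fs]$, compatibly with realization. The exchange morphism is invertible for $BS$, and so (3) follows from Lemma~\ref{lem:tate}(1).
\end{proof}

\section{Stable faces}\label{sec:faces}

\subsection{The stratification by faces}
Let $\alpha=(S,Y_\alpha)$ be a face. By Luna \cite{Lun2}, $\iota_\alpha$ is finite, and a point of $Y_\alpha$ has closed $L_\alpha$-orbit if and only if it has closed $G$-orbit. Let $Y_\alpha^{\st}$ be the set of points with closed orbit and finite stabilizer in $L_\alpha/S$. It is the preimage of an open subset $X_\alpha^{\st}\subseteq X_\alpha$ with finite quotient singularities. We set
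\[
 \Sigma_\alpha=\iota_\alpha(X_\alpha),\qquad\Sigma_\alpha^{\st}=\iota_\alpha(X_\alpha^{\st}).
\]
The torus of a stable face is the identity component of the stabilizer in $T$ of a point of $Y$. Hence $\FF$ is finite. We call $(1,Y)$ the \emph{trivial face}; its chamber ideal is $\Q$.

\begin{lemma}\label{lem:faces}
The subsets $\Sigma_\alpha^{\st}$, for $\alpha\in\FF/\sfW$, partition $X$. For $x\in\Sigma^{\st}_\alpha$, the fiber $\iota_\alpha^{-1}(x)$ is a single $\sfW_\alpha$-orbit contained in $X_\alpha^{\st}$. In particular, $\Sigma_\alpha^{\st}$ is open and dense in $\Sigma_\alpha$, and $\Sigma_\alpha$ determines the class of $\alpha$ in $\FF/\sfW$.
\end{lemma}
\begin{proof}
Let $y\in Y_\alpha$ have closed orbit. Its stabilizer in $L_\alpha$ is the centralizer of $S$ in the reductive group $G_y$. So $y\in Y_\alpha^{\st}$ if and only if $S$ is a maximal torus of $G_y$. This condition depends only on the rank of $G_y$, and hence only on the image of $y$ in $X$. Every $x\in X$ arises in this way from some face, since a maximal torus of a stabilizer can be conjugated into $T$.

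If $(S,y)$ and $(S',y')$ are two such pairs over $x$, some $g\in G$ maps the first to the second. Multiplying $g$ on the right by an element of $L_\alpha$, we may assume that it normalizes $T$. So the two faces are conjugate under $\sfW$. If they are equal, then $g$ defines an element of $\sfW_\alpha$ which maps the image of $y$ in $X_\alpha$ to that of $y'$.
\end{proof}

\subsection{Attracting loci}
Let $C$ be a chamber of $\alpha$ and $\lambda\in C$ a cocharacter. Let $P_C$ be the corresponding parabolic subgroup, whose Levi subgroup is $L_\alpha$, and put
\[
 Y_C^+\coloneqq\{y\in Y\mid\lim_{t\to0}\lambda(t)y\in Y_\alpha\}.
\]
This is a $P_C$-stable affine bundle over $Y_\alpha$ \cite{BB}. It is closed in $Y$ because $Y\to X$ is affine. By the slice theorem for $S$, the points attracted to $y\in Y_\alpha$ by a cocharacter $\nu$ of $S$ are identified with $(\mathrm T_yY)^{\nu>0}$, simultaneously for all $\nu$. So $Y_C^+$ does not depend on $\lambda$, and it contains the points attracted to $y$ by any $\nu\in\overline C$.

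\begin{lemma}\label{lem:cover}
Every point of $Y$ lying over $\Sigma_\alpha^{\st}$ belongs to $G\cdot Y_C^+$ for some chamber $C$ of $\alpha$.
\end{lemma}
\begin{proof}
Let $y'$ be such a point. Its orbit closure contains some $y\in Y_\alpha^{\st}$. By the Hilbert--Mumford criterion \cite[Theorem~1.4]{Kem}, a conjugate of $y'$ is attracted to $y$ by a cocharacter $\nu$, which then lies in $G_y$. Conjugating by $G_y$, we may assume that $\nu$ lies in $S$. Take any $C$ with $\nu\in\overline C$.
\end{proof}

\section{The Mackey formula on the stable locus}\label{sec:mackey}
We fix a stable face $\alpha=(S,Y_\alpha)$ and write $\iota=\iota_\alpha$.

\subsection{Induction and restriction}
Let $K_\alpha$ and $\overline K_\alpha$ be the direct images on $X_\alpha$ of the constant sheaves of $Y_\alpha/L_\alpha$ and $Y_\alpha/(L_\alpha/S)$. Since $S$ is central in $L_\alpha$, we may lift its rational characters linearly to rational characters of $L_\alpha$. By Leray--Hirsch, their Chern classes give an isomorphism
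\begin{equation}\label{eq:gerbe}
 \overline K_\alpha\otimes\Q[\Fs]\xrightarrow{\sim}K_\alpha .
\end{equation}
Over $X_\alpha^{\st}$ we have $\overline K_\alpha=\Q$. So, for $x\in\Sigma_\alpha^{\st}$, the stalk cohomology of $\iota_*K_\alpha$ is the space of functions $\iota^{-1}(x)\to\Q[\Fs]$. The group $\sfW_\alpha$ acts on such functions by $(w\cdot u)(z)=w(u(w^{-1}z))$.

Pullback along $Y_\alpha/L_\alpha\to\FX$ defines the restriction
\[
 \Res_\alpha\colon K\to\iota_*K_\alpha .
\]
Unlike \cite{HenM}, we do not divide it by an Euler class. For a chamber $C$, we have a correspondence of smooth stacks over $X$
\[
 Y_\alpha/L_\alpha\xleftarrow{q}Y_C^+/P_C\xrightarrow{p}\FX ,
\]
in which $p$ is proper and representable of codimension $\deg k_C$. It defines the induction
\[
 \Ind_C=p_*q^*\colon\iota_*K_\alpha\otimes\LL^{\deg k_C}\to K.
\]
Here $q^*$ is an isomorphism, because $q$ is the composite of an affine bundle and a unipotent gerbe.

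\subsection{Mackey formula}
\begin{proposition}\label{prop:mackey}
Let $x\in\Sigma_\alpha^{\st}$. On stalk cohomology at $x$, the map $\Res_\alpha$ is injective, and
\[
 \Res_\alpha\Ind_C(u)=\sum_{w\in\sfW_\alpha}w\cdot(k_Cu).
\]
\end{proposition}
\begin{proof}
Let $y\in Y_\alpha^{\st}$ lie over $x$. By Proposition~\ref{prop:stalks}, the corresponding component of $\Res_\alpha$ is $\HO^*(BG_y)\to\HO^*(BS)$. It is injective since $S$ is a maximal torus of $G_y$.

For the formula, we work over a small analytic neighbourhood $B$ of $x$ with $\iota^{-1}(B)\subseteq X_\alpha^{\st}$. We restrict equivariance to $S$ and localize along the proper map
\[
 p\colon Z=\{(gP_C,y')\mid g^{-1}y'\in Y_C^+\}\longrightarrow Y.
\]

\emph{The fixed flags.} Let $(gP_C,y')\in Z^S$ with $y'\in Y_\alpha^{\st}$. Then $g^{-1}Sg\subseteq P_C$, and we may choose $g$ in its coset so that $g^{-1}Sg\subseteq T$. The torus $gSg^{-1}$ then commutes with $S$, so it lies in $L_\alpha$. For $\lambda\in C$, the cocharacter $g\lambda g^{-1}$ attracts $y'$ to a point of $gY_\alpha$. The orbit map of $L_\alpha/S$ at $y'$ is proper, so this cocharacter lies in $S$. It therefore fixes $y'$, and $y'\in gY_\alpha$.

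It follows that $gSg^{-1}$ fixes $y'$, so $gSg^{-1}=S$ by stability. The components $gY_\alpha$ and $Y_\alpha$ of $Y^S$ meet, so they are equal. Thus $g$ represents an element of $\sfW_\alpha$. As $N_G(S)\cap P_C=L_\alpha$, the fixed locus of $Z$ over $Y_\alpha^{\st}$ is
\[
 \bigsqcup_{w\in\sfW_\alpha}\{wP_C\}\times Y_\alpha^{\st},
\]
and $p$ is an isomorphism from each component onto $Y_\alpha^{\st}$.

\emph{The contributions.} By the localization formula, the restriction of $p_*q^*u$ to $y$ is a sum over these components. Each contributes the restriction of $q^*u$, multiplied by the Euler class of the normal space of $Y_\alpha$ in $Y$ and divided by that of the component in $Z$. For $w=1$, the latter normal space is $\Fg^{C<0}\oplus(\mathrm T_yY)^{C>0}$, so the ratio is $k_C$. The other terms are the translates of this one by $w$. This proves the equality after inverting the nonzero characters of $S$. Since $\Q[\Fs]$ is a domain, it holds as stated.
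\end{proof}

\section{Cohomological integrality}\label{sec:integrality}

\subsection{Splitting the induction}\label{subsec:splitting}
For a nontrivial stable face $\alpha$, put
\[
 E_\alpha\coloneqq(\iota_*\CI_{X_\alpha}\otimes J_\alpha)^{\sfW_\alpha}.
\]
Let $\sfW^0_\alpha$ be the kernel of the action of $\sfW_\alpha$ on $X_\alpha$, and let $J^0_\alpha$ be the space of $\sfW_\alpha^0$-invariants in $J_\alpha$. Apply Proposition~\ref{prop:mackey} to functions supported at one general point of $X_\alpha$. It shows that $\sum_{w\in\sfW^0_\alpha}w(k_Cu)$ is a polynomial for every $u\in\Q[\Fs]$. Hence $J^0_\alpha\subseteq\Q[\Fs]$, and $E_\alpha=(\iota_*\CI_{X_\alpha}\otimes J^0_\alpha)^{\sfW_\alpha}$. We choose
\begin{enumerate}[(i)]
\item morphisms $a\colon\CI_{X_\alpha}\to\overline K_\alpha$ and $b\colon\overline K_\alpha\to\CI_{X_\alpha}$ with $ba=\id$;
\item a graded $\Q$-linear section $s$ of the surjection $\bigoplus_Ck_C\Q[\Fs]\to J_\alpha$;
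\item a graded $\Q$-linear retraction $r\colon\Q[\Fs]\to J^0_\alpha$.
\end{enumerate}
The morphisms in (i) exist by Proposition~\ref{prop:stalks}(2), and they are inverse isomorphisms over $X_\alpha^{\st}$. Using \eqref{eq:gerbe}, we define
\begin{equation}\label{eq:phipsi}
\begin{aligned}
 \phi_\alpha&\colon E_\alpha\hookrightarrow\iota_*\CI_{X_\alpha}\otimes J_\alpha
 \xrightarrow{a\otimes s}\bigoplus_C\iota_*K_\alpha\otimes\LL^{\deg k_C}\xrightarrow{\sum\Ind_C}K,\\
 \psi_\alpha&\colon K\xrightarrow{\Res_\alpha}\iota_*K_\alpha
 \xrightarrow{b\otimes r}\iota_*\CI_{X_\alpha}\otimes J^0_\alpha\xrightarrow{\text{average}}E_\alpha .
\end{aligned}
\end{equation}
Let $E$ be the sum of the $E_\alpha$ over representatives of the nontrivial classes in $\FF/\sfW$. We obtain $\phi\colon E\to K$ and $\psi\colon K\to E$.

\begin{proposition}\label{prop:splitting}
For any choices as above, made for mixed Hodge modules or for constructible complexes, $\psi\phi$ is an automorphism of $E$. On stalk cohomology at $x\in\Sigma_\alpha^{\st}$, the maps $\phi_\alpha$ and $\sum_C\Ind_C$ have the same image.
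\end{proposition}
\begin{proof}
By Proposition~\ref{prop:mackey}, on stalk cohomology at $x$ the map $\Res_\alpha\phi_\alpha$ is $|\sfW_\alpha|$ times the inclusion of $E_\alpha$ in $\iota_*K_\alpha$. The image of $\Res_\alpha\circ\sum_C\Ind_C$ is also the stalk of $E_\alpha$. Since $\Res_\alpha$ is injective there, the second assertion follows. We also see that $\psi_\alpha\phi_\alpha$ acts at $x$ by $|\sfW_\alpha|$.

As $\iota$ is finite, the perverse cohomology sheaves of $E_\alpha$ are intermediate extensions of local systems on a dense open subset of $\Sigma_\alpha$. So $\psi_\alpha\phi_\alpha$ acts on all of them by $|\sfW_\alpha|$. If $\alpha$ and $\beta$ are not conjugate, then $\Sigma_\alpha\neq\Sigma_\beta$ by Lemma~\ref{lem:faces}, and so $\psi_\beta\phi_\alpha$ vanishes on perverse cohomology. Thus $\psi\phi$ is invertible on perverse cohomology, and hence invertible.
\end{proof}

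\subsection{The integrality isomorphism}
\begin{theorem}\label{thm:integrality}
We have $K\cong E\oplus\CI_X$ if the trivial face is stable, and $K\cong E$ otherwise.
\end{theorem}
\begin{proof}
By Proposition~\ref{proposition:dummy}\label{proposition:dummy}\ignorespaces
\end{proof}
\end{document}
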